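\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathrm{T}\,}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title[Spectrum of the SYK model of odd order]{Spectrum of the SYK model of odd order:\\ free energy, largest eigenvalue and\\ zero temperature entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For fixed odd $q\geq3$, the SYK matrix $Q$ of order $q$ is the supercharge of the $\mathcal N=1$ supersymmetric SYK model. We prove that the free energy of $nQ^2$ is given at every temperature by the Schwinger--Dyson equations of Fu, Gaiotto, Maldacena and Sachdev, and that the zero temperature entropy per fermion is $\frac12\log(2\cos\frac{\pi}{2q})$, as they predicted. We deduce the almost sure limit of the largest eigenvalue of $Q$ and the exponential growth rate of the number of eigenvalues in every interval. We also show that the ground state energy of $nQ^2$ is $O(n^{(3-q)/2})$.
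\end{abstract}
\maketitle

\section{Introduction}
Let $n$ be even and let $\psi_1,\dots,\psi_n$ be Majorana fermions, that is, Hermitian matrices of size $L_n=2^{n/2}$ with $\{\psi_i,\psi_j\}=2\delta_{ij}$. The SYK model of order $q$ \cite{SY,MS} is the Hermitian random matrix
\begin{equation}\label{model}
Q=i^{[q/2]}\binom nq^{-1/2}\sum_{1\leq i_1<\dots<i_q\leq n}J_{i_1\cdots i_q}\psi_{i_1}\cdots\psi_{i_q}.
\end{equation}
In this paper the couplings $J_{i_1\cdots i_q}$ are independent standard Gaussian variables and $q\geq3$ is a fixed odd integer. The eigenvalues of $Q$ are denoted by $\lambda_j$, $1\leq j\leq L_n$.

Feng, Tian and Wei found the limiting density of eigenvalues for both even and odd orders \cite{FTD1}, and proved a central limit theorem for linear statistics \cite{FTD2}. They also raised the problem of the largest eigenvalue. Like the free energy, it depends on an exponentially small part of the spectrum, which global laws do not see. For even $q$ these problems have recently been solved. Gamarnik, Pernice, Schmidhuber and Zlokapa \cite{GPSZ} obtained the free energy at high temperature. Basu, Kothari and Midha \cite{BKM} found the largest eigenvalue for $1\ll q\ll\sqrt n$. He \cite{He} obtained the free energy at all temperatures and the largest eigenvalue for all even orders. All three papers assume that $q$ is even.

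The odd case is of a different nature. Two typical terms of \eqref{model} anticommute, so the limiting density is $\frac12(\delta_{-1}+\delta_1)$ \cite{FTD1}. The physical Hamiltonian is $nQ^2$, which is not Gaussian, and $Q$ is its supercharge. This is the $\mathcal N=1$ supersymmetric SYK model of Fu, Gaiotto, Maldacena and Sachdev \cite{FGMS}. From a formal path integral and numerical evidence, they predicted that its free energy is determined by coupled equations for a fermion and a boson. They also predicted that supersymmetry is restored as $n\to\infty$, meaning that the ground state energy vanishes, and that the entropy per fermion at zero temperature is
\[
S_q=\frac12\log\Big(2\cos\frac{\pi}{2q}\Big).
\]
We will prove these predictions for the free energy, the ground state energy per fermion and the entropy, and we will determine the whole spectrum of $Q$ on the exponential scale.

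For a real Lipschitz function $G$ on $[0,1]$ with $G(0)=1$ and $G(1-\tau)=G(\tau)$, and for odd $m$ and $k\in\Z$, put
\[
x_m=\frac{m\pi}2\int_0^1G(\tau)\sin(m\pi\tau)\,d\tau,\qquad
y_k=2q\int_0^1G(\tau)^{q-1}\cos(2k\pi\tau)\,d\tau .
\]
For $t\in\R$, let $\cA_t$ be the set of such functions with $x_m>0$ and $1+ty_k>0$ for all $m,k$. With $\varphi(u)=u-\log(1+u)\geq0$, define
\begin{equation}\label{F}
F_t(G)=\frac12\log2-t+\sum_{m>0\text{ odd}}\varphi(x_m-1)+\frac12\sum_{k\in\Z}\varphi(ty_k),\qquad p(t)=\inf_{\cA_t}F_t .
\end{equation}
In our normalization, the Schwinger--Dyson equations \cite[(2.12), (2.21)]{FGMS} for the fermion and boson two-point functions $G$ and $D$ are
\begin{equation}\label{SD}
\begin{gathered}
\widehat D_k:=\int_0^1D(\tau)\cos(2k\pi\tau)\,d\tau=\frac{y_k}{2(1+ty_k)},\\
m\pi\Big(\frac1{x_m}-1\Big)=\int_0^1\Sigma(\tau)\sin(m\pi\tau)\,d\tau,\qquad \Sigma=8q(q-1)t^2DG^{q-2}.
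\end{gathered}
\end{equation}
In \S\ref{free} we prove the following.

\begin{thm}\label{main1}
For every $t\in\R$, the equations \eqref{SD} have exactly one solution $(G_t,D_t)$ such that $G_t\in\cA_t$ and $D_t$ is continuous, nonnegative and symmetric about $1/2$. The function $G_t$ is the unique minimizer of $F_t$, and $p$ is convex and $C^1$. Almost surely, for all $t\in\R$,
\[
\lim_{n\to\infty}\frac1n\log\Tr e^{-tnQ^2}=p(t).
\]
\end{thm}

Positive $t$ is the usual inverse temperature. Negative $t$ probes the eigenvalues with $|\lambda_j|>1$. In \S\ref{zero} we analyze the limit $t\to+\infty$.

\begin{thm}\label{main2}
The function $p(t)$ decreases to $S_q$ as $t\to+\infty$. Every locally uniform limit point $G_\infty$ of the functions $\tau\mapsto G_t(\tau/t)$ as $t\to+\infty$ satisfies
\begin{equation}\label{b}
\lim_{\tau\to\infty}\tau^{1/q}G_\infty(\tau)=b,\qquad b^q=\frac{1}{2\pi q}\tan\frac{\pi}{2q}.
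\end{equation}
\end{thm}

The decay \eqref{b} is the superconformal behavior predicted in \cite[(2.29)]{FGMS}. In \S\ref{spec} we deduce a description of the spectrum.

\begin{thm}\label{main3}
The limit $\kappa_q^2=\lim_{t\to-\infty}p(t)/|t|$ exists, $\sqrt2\leq\kappa_q<\infty$, and almost surely
\[
\lim_{n\to\infty}\max_j\lambda_j=-\lim_{n\to\infty}\min_j\lambda_j=\kappa_q .
\]
The function $s(\lambda)=\inf_{t\in\R}(p(t)+t\lambda^2)$ is continuous on $[-\kappa_q,\kappa_q]$ and positive in the interior, with $s(0)=S_q$ and $s(\pm1)=\frac12\log2$. Almost surely, for every open interval $I$ that meets $(-\kappa_q,\kappa_q)$,
\[
\lim_{n\to\infty}\frac1n\log\#\{j:\lambda_j\in I\}=\sup_{\lambda\in I\cap[-\kappa_q,\kappa_q]}s(\lambda).
\]
\end{thm}

Thus the spectrum fills the interval $[-\kappa_q,\kappa_q]$, although the limiting density consists of two atoms. Theorem \ref{main3} shows that the ground state energy of $nQ^2$ is $o(n)$. An independent topological argument gives much more.

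\begin{thm}\label{main4}
There is a constant $C$, depending only on $q$, such that with probability at least $1-e^{-n}$,
\[
\min_j n\lambda_j^2\leq Cn^{(3-q)/2}.
\]
\end{thm}

So the total ground state energy is bounded for $q=3$ and tends to zero for $q\geq5$.

\begin{rem}
The numerical results of \cite{FGMS} indicate that the ground state energy is exponentially small in $n$. We do not prove this. Nor do we treat growing $q$, non-Gaussian couplings or local statistics.
\end{rem}

The proof of Theorem \ref{main1} starts by writing $nQ^2$ as a sum of $n$ squares $B_i^2$, up to a constant and a small error. This is an operator form of the auxiliary boson of \cite{FGMS}. To factorize correlation functions we couple the model weakly to auxiliary fermions, a device due to He \cite{He}. The new difficulties are that the operators $B_i$ are not uniformly bounded and that mixed boson--fermion correlations appear. We handle the first by orthogonal invariance and show that the mixed correlations vanish. Theorem \ref{main2} rests on an exact identity which writes $F_t-S_q$ as a sum of nonnegative terms. It is of Bogomolny type \cite{Bo}, and its form is suggested by the superconformal symmetry described in \cite{FGMS}. A second identity, reminiscent of the sum rule in \cite{GPS}, gives \eqref{b} and allows us to show that these terms tend to zero.

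\section{Preliminary}
\subsection{Notations and basic properties}
We write $C,c$ for positive constants that do not depend on $n$ and may change from line to line. Let $M=\binom nq$ and let $J\in\R^M$ be the vector of couplings. For $R=\{i_1<\dots<i_k\}$, set $\Psi_R=i^{[k/2]}\psi_{i_1}\cdots\psi_{i_k}$. These matrices are Hermitian and unitary, and
\[
\Psi_R\Psi_S=(-1)^{|R||S|-|R\cap S|}\Psi_S\Psi_R .
\]
We have $Q=M^{-1/2}\sum_{|R|=q}J_R\Psi_R$. Since $\psi_1\cdots\psi_n$ anticommutes with $Q$, the spectrum of $Q$ is symmetric about $0$.

For $|R|=q$ and $i\in R$, put $U_{R,i}=\psi_i\Psi_R=\Psi_R\psi_i=\pm\Psi_{R\setminus\{i\}}$. Define
\[
B_i=\frac{\sqrt n}2\{Q,\psi_i\}=\sqrt{\frac nM}\sum_{R\ni i}J_RU_{R,i},\qquad \cB=\frac1n\sum_{i=1}^nB_i^2 .
\]
Let $Y_j=M^{-1}\sum_{|R\cap S|=j}J_RJ_S\Psi_R\Psi_S$, where $R,S$ run over sets of size $q$. By the commutation rule, $Y_j=0$ for even $j$. Since $U_{R,i}U_{S,i}=\Psi_R\Psi_S$, we get
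\begin{equation}\label{squares}
Q^2=\sum_{j\text{ odd}}Y_j,\qquad \cB=\sum_{j\text{ odd}}jY_j,\qquad Y_q=|J|^2/M .
\end{equation}

\subsection{Norm estimates}
For even $k$, bounds like the next one appear in \cite{ACKK}.

\begin{lem}\label{HS}
For real $h=(h_R)_{|R|=k}$, the matrix $A=\sum h_R\Psi_R$ satisfies $\|A\|^2\leq C_kn^{[k/2]}|h|^2$.
\end{lem}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $A_S=\sum_{R\supset S}h_R\Psi_R$. Up to a phase, $\Psi_SA_S$ is a sum of the same type of degree $k-|S|$. Hence $\sum_{S\neq\emptyset}\|A_S\|^2\leq Cn^{[(k-1)/2]}|h|^2$. For even $k$, apply Cauchy--Schwarz to $kA=\sum_iA_{\{i\}}$. For odd $k$, disjoint monomials anticommute, so inclusion--exclusion gives $A^2=\sum_{S\neq\emptyset}(-1)^{|S|-1}A_S^2$.
\end{proof}

\begin{lem}\label{norms}
The function $N(J)=\|Q\|+\|\cB\|^{1/2}$ is a seminorm with $N(J)\leq Cn^{-(q+1)/4}|J|$ and $\e N\leq C$. Almost surely, $\|\cB-Q^2-(q-1)\|\to0$.
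\end{lem}
\begin{proof}
The quantity $\|\cB\|^{1/2}$ is the norm of the column $(n^{-1/2}B_i)_i$, which is linear in $J$. The bound on $N(J)$ follows from Lemma \ref{HS}, applied to $Q$ and to each $B_i$.

Write $n^{-1/2}B_i=\sum_{r=1}^qb_{i,r}$, where $b_{i,r}$ collects the sets $R$ whose $r$-th smallest element is $i$. For fixed $r$ these matrices are independent. In $\e b_{i,r}^{2k}$ only the products in which every $R$ occurs an even number of times survive, and these products are $\pm I$. Hence $\e b_{i,r}^{2k}\leq(2k-1)!!(q/n)^kI$, and so $\e\exp(nb_{i,r}^2/4q)\leq\sqrt2\,I$. As in \cite{AW}, we apply the Golden--Thompson inequality once for each $i$ and obtain
\[
\e\Tr\exp\Big(\frac n{4q}\sum_ib_{i,r}^2\Big)\leq2^n .
\]
Since $\cB\leq q\sum_{i,r}b_{i,r}^2$, this gives $\e\|\cB\|\leq C$.

Now let $3\leq j<q$. There are at most $CM^2n^{-3}$ pairs with $|R\cap S|=j$. Mixed moments of the couplings are nonnegative and $n$ is even, so Gaussian hypercontractivity gives
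\[
\e\|Y_j\|^n\leq\e\Tr Y_j^n\leq L_n\,\e\Big(M^{-1}\sum_{|R\cap S|=j}J_RJ_S\Big)^n\leq(Cn\cdot n^{-3/2})^n .
\]
The remaining claims follow from \eqref{squares} and the Borel--Cantelli lemma.
\end{proof}

In particular $N$ is $C/n$-Lipschitz. By Gaussian concentration there is $C_0=C_0(q)$ such that, for any fixed $A,k$ and large $n$,
\begin{equation}\label{tail}
\e\big[e^{AnN^2}(1+N)^k;\,N>C_0\big]\leq e^{-cn^2}.
\end{equation}

\begin{lem}\label{anneal}
For fixed $t\in\R$, almost surely
\[
\log\Tr e^{-tnQ^2}=\log\e\Tr e^{-tn\cB}+tn(q-1)+o(n).
\]
\end{lem}
\begin{proof}
On $\{N\leq C_0\}$ we have $\|\cB(J)-\cB(J')\|\leq2C_0N(J-J')$, so $f=\log\Tr e^{-tn\cB}$ is $C|t|$-Lipschitz there. Extend it to a function $\tilde f$ on $\R^M$ with the same Lipschitz constant. By Gaussian concentration and \eqref{tail}, $\log\e e^f=\e\tilde f+O(1)$, and $f=\e\tilde f+o(n)$ almost surely. Now use the last claim of Lemma \ref{norms}.
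\end{proof}

\section{Schwinger--Dyson equations and free energy}\label{free}
In this section $t$ is fixed and $n$ is large. Constants may depend on $t$ and on the length of the words defined below.

\subsection{Auxiliary fermions}
We enlarge the space by annihilation operators $\chi_{i\alpha}$, $1\leq i\leq n$, $0\leq\alpha\leq n$. They satisfy the canonical anticommutation relations and anticommute with all $\psi_j$. Let $\varepsilon_\alpha=2^{-\alpha}/\log n$, and take $z=(z_\alpha)$ in the box where $\operatorname{Re}z_\alpha,\operatorname{Im}z_\alpha\in[\varepsilon_\alpha,2\varepsilon_\alpha]$. Define
\[
K=tn\cB+\sum_{i,\alpha}\big(\alpha\chi_{i\alpha}^*\chi_{i\alpha}+z_\alpha\psi_i\chi_{i\alpha}+\bar z_\alpha\chi_{i\alpha}^*\psi_i\big),
\]
$Z=Z(t,z)=\e\Tr e^{-K}$ and $\langle A\rangle=Z^{-1}\e\Tr(e^{-K}A)$. The terms containing $z$ have total norm $O(n/\log n)$. Therefore
\begin{equation}\label{remove}
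\frac1n\log\frac{Z(t,z)}{Z(0,z)}=f_n(t)+O\Big(\frac1{\log n}\Big),\qquad f_n(t):=\frac1n\log\big(L_n^{-1}\e\Tr e^{-tn\cB}\big).
\end{equation}
By \eqref{tail}, $\langle N^k\rangle\leq C_k$ for large $n$, with $C_k$ independent of $t$.

Put $A(\tau)=e^{\tau K}Ae^{-\tau K}$. A \emph{letter} at site $i$ is one of $\psi_i(\tau)$, $B_i(\tau)$, $\chi_{i\alpha}(\tau)$, $\chi_{i\alpha}^*(\tau)$ with $\tau\in[0,1]$. A \emph{word} is a product of letters. The symbol $\mathrm T$ arranges the factors in decreasing order of time, keeps the written order at equal times, and includes the sign of the induced permutation of the odd factors. All letters except the $B_i$ are odd. Let
\[
O_\alpha=\frac1n\sum_i\psi_i\chi_{i\alpha},\qquad \widetilde O_\alpha=O_\alpha-\langle O_\alpha\rangle,\qquad P_\alpha=\frac1n\sum_iB_i\chi_{i\alpha},
\]
and $v_\alpha=\langle\widetilde O_\alpha^*\widetilde O_\alpha+\widetilde O_\alpha\widetilde O_\alpha^*\rangle$.

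\begin{lem}\label{words}
For every word $X$ we have $|\langle\T X\rangle|\leq C$ and $|\langle\T P_\alpha(\tau)X\rangle|\leq Cn^{-1/2}$. If $\tau$ is at distance at least $\delta$ in $\R/\Z$ from all the times in $X$, then $|\langle\T\widetilde O_\alpha(\tau)X\rangle|\leq Cv_\alpha^{\delta/2}$.
\end{lem}
\begin{proof}
Write $\chi_{i\alpha}=(\eta_i+i\eta_i')/2$ with Majorana fermions $\eta_i,\eta_i'$. If we replace each $\psi_i$ by $\psi_i+u\eta_i$ in \eqref{model}, we get a polynomial in $u\in\R$ of degree $q$ and norm $(1+u^2)^{q/2}\|Q\|$. Its linear coefficient is $n^{-1/2}\sum_i\eta_iB_i$, which therefore has norm at most $C\|Q\|$. The same holds for $\eta'$, so $\|P_\alpha\|\leq Cn^{-1/2}N$.

Let $O$ be one of $I$, $\sqrt nP_\alpha$, $\widetilde O_\alpha$, so that $\|O\|\leq C(1+N)$. Apply an orthogonal transformation of the site index simultaneously to the $\psi_i$, the $\chi_{i\alpha}$ and the antisymmetric tensor $J$. This preserves the trace, the law of $J$, $K$ and $O$, while $(B_i)$ transforms as a vector. Hence $\langle\T O(\tau)X\rangle$ is an $O(n)$-invariant tensor in the sites of $X$. By the first fundamental theorem of invariant theory \cite{We}, it is a linear combination of products of Kronecker deltas, one for each pairing of the letters. The coefficient of a pairing is the value of the tensor when its pairs carry distinct sites. So it suffices to treat a word made of $k$ pairs at distinct sites. By symmetry, we may average the site of the $r$-th pair over a set $I_r$, where $I_1,\dots,I_k$ are disjoint sets of size $[n/k]$.

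List $O$ and the letters in time order as $A_1,\dots,A_l$. Let $\Phi(w)$ be the average over the sites of
\[
Z^{-1}\e\Tr\big(e^{-w_1K}A_1\cdots e^{-w_lK}A_l\big).
\]
Our correlation is $\pm\Phi(w)$, where the $w_j$ are the gaps between consecutive times on $\R/\Z$. The function $\Phi$ is bounded and continuous on the tube $\operatorname{Re}w_j\geq0$, $\sum w_j=1$, and analytic inside. As in \cite{Ar}, the three lines theorem gives $|\Phi(w)|\leq\prod_jm_j^{w_j}$, where $m_j$ is the supremum of $|\Phi|$ over the points with $\operatorname{Re}w_j=1$.

At such a point $\Phi=\langle Y\rangle$, where $Y$ is an averaged product of the $A$'s and of unitaries that commute with $K$ and do not depend on the sites. We bound $Y$ by row and column norms (compare \cite{Bu}). Give the $r$-th pair an auxiliary space with orthonormal basis $e_0,(e_i)_{i\in I_r}$. Replace its left letter $V_i$ by $\sum_iV_i\otimes e_0e_i^*$ and its right letter $V_i'$ by $\sum_iV_i'\otimes e_ie_0^*$. These operators have norm at most $\sqrt n(1+N)$. The compression of the resulting product to $e_0\otimes\dots\otimes e_0$ is $Y\prod_r|I_r|$. Thus $\|Y\|\leq C(1+N)^l$ and $m_j\leq C$.

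If $O=\widetilde O_\alpha$ and the $j$-th gap is adjacent to $O$, then $O$ is the first or last factor of $Y$ apart from unitaries. Cauchy--Schwarz then gives $m_j\leq Cv_\alpha^{1/2}$. Since $w_j\geq\delta$ for this gap, the last claim follows.
\end{proof}

Gaussian integration by parts and Duhamel's formula give
\begin{equation}\label{ibp}
\langle J_R\T X\rangle=\langle\T\partial_RX\rangle-t\sqrt{\frac nM}\sum_{l\in R}\int_0^1\langle\T\{B_l,U_{R,l}\}(\sigma)X\rangle\,d\sigma .
\end{equation}
Here $\partial_R$ is the derivation that replaces $B_j(\tau)$ by $\sqrt{n/M}\,U_{R,j}(\tau)$ if $j\in R$ and kills all other letters. By Lemma \ref{words}, $\langle J_R\T X\rangle=O(\sqrt{n/M})$. We also have $[B_i,\psi_i]=0$ and
\begin{align}
[B_j,\psi_i]&=2\sqrt{\frac nM}\sum_{R\ni i,j}J_RU_{R,j}\psi_i\qquad(j\neq i),\notag\\
[K,\psi_i]&=2t\sqrt{\frac nM}\sum_{R\ni i}\ \sum_{j\in R\setminus\{i\}}J_R\{B_j,U_{R,j}\psi_i\}+2\sum_\alpha(\bar z_\alpha\chi_{i\alpha}^*-z_\alpha\chi_{i\alpha}),\label{eom}\\
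[K,\chi_{i\alpha}]&=-\alpha\chi_{i\alpha}-\bar z_\alpha\psi_i.\label{eom2}
\end{align}
There are $qM/n$ sets $R$ containing $i$, and $O(M/n^2)$ sets containing $i$ and $j$. So the insertion of $[K,\psi_i]$ in a word gives a correlation of size $O(1)$, and the insertion of $[B_j,\psi_i]$ gives $O(1/n)$. This proves the following lemma.

\begin{lem}\label{cont}
As a function of the time of a letter $\psi_i$, the correlation $\langle\T X\rangle$ has derivative $O(1)$ away from the other times. It jumps by $O(1/n)$ when this letter passes any letter other than another $\psi_i$.
\end{lem}

\begin{lem}\label{choice}
For each $n$ one can choose $z$ in the box so that $v_\alpha\leq C_\alpha n^{-1/3}$ for all $\alpha\leq n$.
\end{lem}
\begin{proof}
Let $A=\widetilde O_\alpha+\widetilde O_\alpha^*$ and $h(\tau)=\langle A(\tau)A\rangle\geq0$. The first derivative of $n^{-1}\log Z$ in $\operatorname{Re}z_\alpha$ is bounded by $2$, and the second derivative is $n\int_0^1h$. So the average of $\int_0^1h$ over the box is at most $4/(n\varepsilon_\alpha)$. By \eqref{eom}, \eqref{eom2} and the estimates above, $|h'|\leq C_\alpha$. Hence $h(0)^2\leq C_\alpha\int_0^1h$. The same argument applies to $\operatorname{Im}z_\alpha$. The average of $v_\alpha$ is therefore at most $C_\alpha'n^{-1/3}$. Choose $z$ at which $\sum_\alpha2^{-\alpha}v_\alpha/C_\alpha'$ does not exceed its average.
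\end{proof}

\subsection{Factorization and the limit equations}
From now on $z$ is chosen as in Lemma \ref{choice}. Define
\[
G^{(n)}(\tau-\sigma)=\langle\T\psi_1(\tau)\psi_1(\sigma)\rangle,\qquad D^{(n)}(\tau-\sigma)=\langle\T B_1(\tau)B_1(\sigma)\rangle .
\]
The first function is antiperiodic and the second is periodic, with period $1$.

\begin{lem}\label{factor}
Let $X$ be a fixed word in the $\psi$'s and $B$'s with no letter at site $i$. For distinct $\tau,\sigma\in[0,1)$, as $n\to\infty$,
\[
\langle\T\psi_i(\tau)\psi_i(\sigma)X\rangle-G^{(n)}(\tau-\sigma)\langle\T X\rangle\to0,\qquad
\langle\T B_i(\tau)\psi_i(\sigma)X\rangle\to0 .
\]
\end{lem}
\begin{proof}
Let $A$ be $\psi_i$ or $B_i$. The operator $\chi_{i\alpha}$ anticommutes with the $\psi$'s and commutes with the $B$'s. So $\sigma\mapsto\langle\T A(\tau)\chi_{i\alpha}(\sigma)X\rangle$ is continuous and takes opposite values at $0$ and $1$. Solving the linear differential equation given by \eqref{eom2}, we find
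\begin{equation}\label{bath}
\langle\T(A\chi_{i\alpha})(\tau)X\rangle=-\bar z_\alpha\int_0^1g_\alpha(\tau-\sigma)\langle\T A(\tau)\psi_i(\sigma)X\rangle\,d\sigma,
\end{equation}
where $g_\alpha$ is antiperiodic and $g_\alpha(u)=e^{-\alpha u}/(1+e^{-\alpha})$ on $(0,1)$. The left side is the same for all sites $i$ that do not occur in $X$. By Lemma \ref{words}, replacing $A\chi_{i\alpha}$ by its average $O_\alpha$ or $P_\alpha$ changes it by $O(1/n)$.

Let $r_n(\sigma)$ be either expression in the lemma. For the first one, Lemma \ref{cont} allows us to assume that $\tau$ is not among the times of $X$ modulo $1$, and we subtract from \eqref{bath} the same identity for the empty word, multiplied by $\langle\T X\rangle$. By Lemmas \ref{words} and \ref{choice}, in both cases
\[
\Big|\int_0^1g_\alpha(\tau-\sigma)r_n(\sigma)\,d\sigma\Big|\leq C_\alpha n^{-c}\log n\to0
\]
for each fixed $\alpha$. By the Weierstrass theorem, the functions $g_\alpha(\tau-\cdot)$ span a dense subspace of $L^1(0,1)$. The $r_n$ are bounded, so they tend to zero weakly. By Lemma \ref{cont}, on each side of $\tau$ they are uniformly Lipschitz up to finitely many jumps of size $O(1/n)$. Hence they tend to zero pointwise.
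\end{proof}

By a \emph{Lehmann function} we mean a function on $[0,1]$ of the form
\[
f(\tau)=\int_{[0,\infty)}\frac{\cosh(E(1/2-\tau))}{\cosh(E/2)}\,\mu(dE)
\]
with a finite positive measure $\mu$. It is nonnegative, convex and symmetric. Products of Lehmann functions are Lehmann functions. For odd $m$ and $k\neq0$,
\begin{equation}\label{leh}
\begin{gathered}
\frac{m\pi}2\int_0^1f\sin(m\pi\tau)\,d\tau=\int\frac{(m\pi)^2}{(m\pi)^2+E^2}\,d\mu,\\
\int_0^1f\cos(2k\pi\tau)\,d\tau=\int\frac{2E\tanh(E/2)}{(2k\pi)^2+E^2}\,d\mu .
\end{gathered}
\end{equation}
Diagonalizing $K$ shows that $G^{(n)}$ and $D^{(n)}$ are Lehmann functions on $[0,1]$. The $G^{(n)}$ are uniformly Lipschitz with $G^{(n)}(0)=1$, so their measures are tight. Also $D^{(n)}\leq D^{(n)}(0)=\langle\cB\rangle\leq C$. Every subsequence therefore has a further subsequence along which $G^{(n)}$ converges uniformly to a Lipschitz Lehmann function $G$, and $D^{(n)}$ converges pointwise on $[0,1]$ to some $D\geq0$.

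\begin{lem}\label{limit}
For any such limit, $G\in\cA_t$, $D$ is continuous, and \eqref{SD} holds.
\end{lem}
\begin{proof}
Take $R=\{1,\dots,q\}$. Expand $B_1(0)$ in $D^{(n)}(\tau)$, and use \eqref{ibp} and the symmetry between sites. For $\tau\in[0,1)$ this gives
\[
D^{(n)}(\tau)=q\langle U_{R,1}(\tau)U_{R,1}(0)\rangle-tq\sum_{l\in R}\int_0^1\langle\T B_1(\tau)\{B_l,U_{R,l}\}(\sigma)U_{R,1}(0)\rangle\,d\sigma .
\]
By Lemma \ref{cont}, the order of a $\psi$ and a $B$ at equal times does not matter in the limit. If $l\neq1$, the only letters at site $1$ are $B_1(\tau)$ and $\psi_1(\sigma)$, so the term tends to zero by Lemma \ref{factor}. In the other terms we use Lemma \ref{factor} to remove the pairs of $\psi$'s one at a time. Since $U_{R,1}^2=I$, dominated convergence gives
\begin{equation}\label{Deq}
D(\tau)=qG(\tau)^{q-1}-2tq\int_0^1D(\tau-\sigma)G(\sigma)^{q-1}\,d\sigma .
\end{equation}
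So $D$ is continuous and $\widehat D_k(1+ty_k)=y_k/2$. By \eqref{leh}, $\widehat D_k\geq0$, $y_k\geq0$ and $0<x_m\leq1$. It follows that $1+ty_k>0$, so $G\in\cA_t$ and the first equation in \eqref{SD} holds.

Next insert \eqref{eom} in the derivative of $G^{(n)}$ and apply \eqref{ibp}. The term with $\partial_RX$ vanishes because $\{U_{R,j},U_{R,j}\psi_1\}=0$. Up to $O(1/\log n)$, the derivative at $\tau\in(0,1)$ is
\[
-2q(q-1)t^2\sum_{l\in R}\int_0^1\langle\T\{B_2,U_{R,2}\psi_1\}(\tau)\{B_l,U_{R,l}\}(\sigma)\psi_1(0)\rangle\,d\sigma .
\]
If $l\neq2$, the only letters at site $2$ are $B_2(\tau)$ and $\psi_2(\sigma)$, so the term tends to zero. For $l=2$, write $U_{R,2}=\psi_1V$, where $V$ is a monomial in $\psi_3,\dots,\psi_q$. Then $V^2=-I$ and $U_{R,2}\psi_1=-V$. The integrand tends to $4D(\tau-\sigma)$ times the limit of
\[
\langle\T V(\tau)V(\sigma)\psi_1(\sigma)\psi_1(0)\rangle,
\]
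which is $-G(\tau-\sigma)^{q-2}G(\sigma)$. Therefore $G'(\tau)=\int_0^1\Sigma(\tau-\sigma)G(\sigma)\,d\sigma$, with $\Sigma$ extended antiperiodically. Integrating against $e^{im\pi\tau}$ gives
\[
2x_m-2=-\frac{2x_m}{m\pi}\int_0^1\Sigma(\tau)\sin(m\pi\tau)\,d\tau,
\]
which is the second equation in \eqref{SD}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Let $(G,D)$ be any solution of \eqref{SD} as in the theorem. Let $\widetilde G\in\cA_t$ have coefficients $\tilde x_m,\tilde y_k$. We have $\varphi'(x_m-1)=1-1/x_m$ and $\varphi'(ty_k)=2t\widehat D_k$. The convexity of $\varphi$ and Parseval's identity give
\begin{align*}
F_t(\widetilde G)-F_t(G)&\geq\sum_{m>0\text{ odd}}\Big(1-\frac1{x_m}\Big)(\tilde x_m-x_m)+t^2\sum_k\widehat D_k(\tilde y_k-y_k)\\
&=-\frac14\int_0^1\Sigma\,(\widetilde G-G)+2qt^2\int_0^1D\,(\widetilde G^{q-1}-G^{q-1})\\
&=2qt^2\int_0^1D\,\big(\widetilde G^{q-1}-G^{q-1}-(q-1)G^{q-2}(\widetilde G-G)\big)\geq0,
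\end{align*}
because $q-1$ is even and $D\geq0$. The first inequality is strict unless $\widetilde G=G$. So $G$ is the unique minimizer, and it determines $D$. Together with Lemma \ref{limit}, this proves the existence and uniqueness of $(G_t,D_t)$. It also shows that $G_t$ is a Lehmann function and that $\langle\cB\rangle=D^{(n)}(0)\to D_t(0)$ along the full sequence.

For $G_t$ we have $0\leq y_k\leq2q$, $\sum_ky_k=2q$ and $\sum_k\widehat D_k=D_t(0)\leq C$. Moreover $(1+ty_k)^{-1}=1-2t\widehat D_k\leq1+C|t|$. Hence, locally uniformly in $t$ and for $t'$ close to $t$, we have $G_t\in\cA_{t'}$, and Taylor's formula gives
\begin{equation}\label{semi}
p(t')\leq F_{t'}(G_t)\leq p(t)+(t'-t)\big(q-1-D_t(0)\big)+C(t'-t)^2 .
\end{equation}
So $p$ is locally Lipschitz, and $p'(t)=q-1-D_t(0)$ wherever $p$ is differentiable.

The functions $f_n$ in \eqref{remove} are convex, and they are locally bounded by \eqref{tail}. Let $f$ be a locally uniform limit along a subsequence. Fix $t$ and the corresponding $z$. The convex functions $n^{-1}\log(Z(\cdot,z)/Z(0,z))$ also converge to $f$, and their derivatives at $t$ are $-\langle\cB\rangle\to-D_t(0)$. Hence $-D_t(0)$ is a subgradient of $f$ at $t$. Since $f(0)=0$ and $p(0)=\frac12\log2$, we conclude that
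\[
f(t)+t(q-1)+\tfrac12\log2=p(t).
\]
Thus $p$ is convex, and \eqref{semi} shows that it is $C^1$. Lemma \ref{anneal} gives the almost sure convergence for rational $t$, and convexity extends it to all $t$. \qed

\section{The zero temperature limit}\label{zero}
Throughout this section $\gamma=1/q$, and constants depend only on $q$.

\subsection{An exact identity}
For $G\in\cA_t$ and $k\in\Z$, define the positive numbers
\[
a_k=\Big(1-\frac{\gamma}{2k+1}\Big)x_{2k+1},\qquad d_k=\frac{a_k+a_{-k}}2 .
\]

\begin{lem}\label{bps}
For every $G\in\cA_t$ we have $\sum_kd_ky_k=2(q-1)$ and
\begin{equation}\label{bog}
F_t(G)=S_q+\frac12\sum_{k\in\Z}\varphi\big(d_k(1+ty_k)-1\big)+\frac12\sum_{k\in\Z}\log\frac{d_k}{\sqrt{a_ka_{-k}}} .
\end{equation}
All terms in the two sums are nonnegative. In particular $p(t)\geq S_q$ for all $t$.
\end{lem}
\begin{proof}
Integration by parts gives $x_m=1+\frac12\int_0^1G'\cos(m\pi\tau)\,d\tau$. Therefore
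\[
d_k=1+\frac12\int_0^1\big(G'\cos\pi\tau-\gamma\pi G\sin\pi\tau\big)\cos(2k\pi\tau)\,d\tau .
\]
By Parseval's identity and $q\gamma=1$,
\[
\sum_k(d_k-1)y_k=\int_0^1\big(G^q\cos\pi\tau\big)'\,d\tau=-2 .
\]
Since $\sum_ky_k=2q$, the first claim follows.

Restrict the two sums in \eqref{bog} to $|k|\leq k_0$. By the symmetry $k\to-k$, they add up to
\[
\frac12\sum_{|k|\leq k_0}\big[\varphi(a_k-1)+\varphi(ty_k)+t(d_k-1)y_k\big].
\]
The last term contributes $-t$ as $k_0\to\infty$. With $m=2k+1$,
\[
\varphi(a_k-1)=\varphi(x_m-1)-\gamma x_m/m-\log(1-\gamma/m).
\]
The terms $x_m/m$ cancel in pairs because $x_{-m}=x_m$. Finally,
\[
\prod_{m>0\text{ odd}}(1-\gamma^2/m^2)=\cos(\pi\gamma/2).
\]
Comparison with \eqref{F} gives \eqref{bog}.
\end{proof}

It remains to find functions for which both sums in \eqref{bog} are small. We will build them from a solution at zero temperature.

\subsection{The zero temperature solution}
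For a function $f$ on $(0,\infty)$, write $\cS f(\omega)=\int_0^\infty f(\tau)\sin\omega\tau\,d\tau$ and $\cC f(\omega)=\int_0^\infty f(\tau)\cos\omega\tau\,d\tau$. If $0<\theta<1$, then splitting the integral at $1/\omega$ and integrating by parts shows that
\begin{equation}\label{osc}
|f|+\tau|f'|\leq\tau^{-\theta}\quad\Longrightarrow\quad|\cS f|+|\cC f|\leq C_\theta\,\omega^{\theta-1}.
\end{equation}

\begin{lem}\label{exist}
Every sequence $t\to+\infty$ has a subsequence along which $G_t(\tau/t)$ converges locally uniformly to $G_\infty(\tau)=\int e^{-E\tau}\rho(dE)$, where $\rho$ is a probability measure on $[0,\infty)$. The limit is Lipschitz, $G_\infty(\tau)\leq C\tau^{-\gamma}$, and
\begin{equation}\label{zeroeq}
x(\omega)\big(1+y(\omega)\big)=1\quad(\omega>0),\qquad\text{where }x=\omega\,\cS G_\infty,\quad y=4q\,\cC(G_\infty^{q-1}).
\end{equation}
\end{lem}
\begin{proof}
Since $Q^2\geq0$, the function $p$ is nonincreasing. So \eqref{bog} gives, for $G_t$ with $t>0$,
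\begin{equation}\label{defect}
\sum_k\varphi\big(d_k(1+ty_k)-1\big)\leq C,\qquad\text{and hence}\qquad t\,x_{2k+1}y_k\leq C\quad(k\geq0).
\end{equation}
Let $0<\tau\leq1/2$ and $k=\lceil1/\tau\rceil$. In the Lehmann representations of $G_t$ and $G_t^{q-1}$, use the bounds
\[
\frac{\cosh(E(1/2-\tau))}{\cosh(E/2)}\leq2e^{-E\tau},\qquad \frac{\sinh(E(1/2-\tau))}{\cosh(E/2)}\leq e^{-E\tau}\tanh\frac E2,
\]
and $e^{-E\tau}\leq C/(1+E^2\tau^2)$. With \eqref{leh} they give $G_t(\tau)\leq Cx_{2k+1}$ and $-(G_t^{q-1})'(\tau)\leq C\tau^{-2}y_k$. Therefore $-(G_t^q)'(\tau)\leq C/(t\tau^2)$. Also $x_1\geq G_t(1/2)$ and $y_0\geq G_t(1/2)^{q-1}$, so $G_t(1/2)^q\leq C/t$. Integrating, we obtain
\begin{equation}\label{decay}
G_t(\tau)\leq C(t\tau)^{-\gamma},\qquad0<\tau\leq1/2 .
\end{equation}

Let $\rho_t$ be the image of the measure of $G_t$ under $E\mapsto E/t$. By \eqref{leh}, $x_m$ is the value of $\int\omega^2(\omega^2+E^2)^{-1}d\rho_t$ at $\omega=m\pi/t$. From \eqref{F} and $p(t)\leq p(0)$ we get $\sum_{m>0}(1-x_m)^2\leq2t$. As $1-x_m$ decreases in $m>0$, this gives $(1-x_m)^2\leq4t/m$. Hence the $\rho_t$ are tight, and we may pass to a weak limit $\rho$. Then $G_t(\tau/t)\to G_\infty(\tau)$ locally uniformly, $G_\infty\leq C\tau^{-\gamma}$, and
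\begin{equation}\label{xrep}
x(\omega)=\int\frac{\omega^2}{\omega^2+E^2}\,\rho(dE).
\end{equation}

If $2\pi k/t\to\omega>0$, then $d_k\to x(\omega)$ and
\[
ty_k=4q\int_0^{t/2}G_t(\tau/t)^{q-1}\cos(2\pi k\tau/t)\,d\tau\to y(\omega),
\]
because the tails are uniformly small by monotonicity and \eqref{decay}. If \eqref{zeroeq} failed at some $\omega$, the sum in \eqref{defect} would be at least $ct$. So \eqref{zeroeq} holds.

Finally, $G_\infty^{q-1}$ is the Laplace transform of a probability measure on $(0,\infty)$, so $y\geq0$ and $\int_0^\infty y=2\pi q$. Hence $\frac\pi2\int E\,d\rho=\int_0^\infty(1-x)\leq2\pi q$, and $G_\infty$ is Lipschitz.
\end{proof}

Since $G_\infty$ is a Laplace transform, its bound implies $\tau^j|G_\infty^{(j)}|\leq C_j\tau^{-\gamma}$ for all $j$. By \eqref{osc} and \eqref{zeroeq},
\begin{equation}\label{xy}
y(\omega)\leq C\omega^{-\gamma},\qquad c\min(1,\omega^\gamma)\leq x(\omega)\leq C\omega^\gamma .
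\end{equation}

\begin{lem}\label{conformal}
The function $G_\infty$ satisfies \eqref{b}.
\end{lem}
\begin{proof}
Put $W=\tau G_\infty'+\gamma G_\infty$ and $u=G_\infty^{q-1}$. Then $\omega x'-\gamma x=-\omega\,\cS W$. By \eqref{zeroeq} and \eqref{xy}, for $\Lambda\geq1$,
\begin{align*}
-4q\int_{1/\Lambda}^\infty\cS W\,\cC u\,d\omega&=\int_{1/\Lambda}^\infty\Big(\frac{x'}x-\frac\gamma\omega\Big)(1-x)\,d\omega\\
&=-\log x(1/\Lambda)-\gamma\log\Lambda+O(1)=O(1).
\end{align*}
Define $W_\Lambda$ and $u_\Lambda$ in the same way from $G_\infty(\tau)e^{-\tau/\Lambda}$. The functions $W-W_\Lambda$ and $u-u_\Lambda$ satisfy the hypothesis of \eqref{osc} with the exponents $\gamma$ and $1-\gamma$ lowered by $\gamma/2$, and with the factor $C\Lambda^{-\gamma/2}$. Hence
\[
|\cS W\,\cC u-\cS W_\Lambda\,\cC u_\Lambda|\leq C\omega^{-1}(\omega\Lambda)^{-\gamma/2}.
\]
Also $|\cS W_\Lambda\,\cC u_\Lambda|\leq\|W_\Lambda\|_1\|u_\Lambda\|_1\leq C\Lambda$, which we use for $\omega<1/\Lambda$. It follows that
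\[
\mathcal I_\Lambda:=\int_0^\infty\cS W_\Lambda\,\cC u_\Lambda\,d\omega=O(1)\qquad\text{uniformly in }\Lambda.
\]

We now compute $\mathcal I_\Lambda$ in the time variable. By Parseval's identity for the Hilbert transform,
\[
\mathcal I_\Lambda=\mathrm{p.v.}\int_0^\infty\!\!\int_0^\infty W_\Lambda(\tau)u_\Lambda(\sigma)\frac{\tau}{\tau^2-\sigma^2}\,d\tau\,d\sigma .
\]
Let $g(r)=e^{\gamma r}G_\infty(e^r)$ and $g_\Lambda(r)=g(r)\exp(-e^r/\Lambda)$. Substituting $\sigma=e^r$ and $\tau=e^{r+v}$, we get $\mathcal I_\Lambda=\int_\R\phi(v)H'(v)\,dv$, where
\[
\phi(v)=\frac{e^{-\gamma v}}{1-e^{-2v}},\qquad H(v)=\int_\R g_\Lambda(r+v)g_\Lambda(r)^{q-1}\,dr .
\]
Here $H'(0)=0$. The function $\phi$ decays exponentially at $\pm\infty$, and $\phi'<0$ on both half-lines. Integration by parts gives
\[
-\mathcal I_\Lambda=\int_\R|\phi'(v)|\big(H(0)-H(v)\big)\,dv=\iint|\phi'(v)|\,\Delta\big(g_\Lambda(r+v),g_\Lambda(r)\big)\,dr\,dv,
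\]
where $\Delta(\xi,\zeta)=\gamma\xi^q+(1-\gamma)\zeta^q-\xi\zeta^{q-1}$. By Young's inequality, $\Delta(\xi,\zeta)>0$ for distinct $\xi,\zeta\geq0$. By Fatou's lemma, the last double integral is finite with $g$ in place of $g_\Lambda$.

The function $g$ is bounded and Lipschitz. So every sequence $r_j\to\infty$ has a subsequence along which $g(\cdot+r_j)$ converges locally uniformly, and the finiteness of the integral forces the limit to be a constant $b'$. With $\ell=e^{r_j}$, we have $\ell^\gamma G_\infty(\ell\tau)\to b'\tau^{-\gamma}$. These functions are monotone and bounded by $C\tau^{-\gamma}$, so their transforms converge:
\[
\ell^\gamma x(1/\ell)\to b'\,\Gamma(1-\gamma)\cos\frac{\pi\gamma}2,\qquad\ell^{-\gamma}y(1/\ell)\to4q(b')^{q-1}\Gamma(\gamma)\cos\frac{\pi\gamma}2 .
\]
By \eqref{zeroeq} the product of these limits is $1$, that is, $2\pi q(b')^q\cot(\pi\gamma/2)=1$. Hence $b'=b$.
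\end{proof}

\subsection{Proof of Theorem \ref{main2}}
By Lemmas \ref{bps}, \ref{exist} and \ref{conformal}, it remains to show that $\limsup_{t\to+\infty} p(t)\leq S_q$. Fix one limit point $G_\infty$. For $0\leq\tau\leq1/2$, define
\[
G_*(\tau)=b\Big(\frac{\sin\pi\tau}\pi\Big)^{-\gamma},\qquad h(\tau)=G_*(\tau)-b\tau^{-\gamma},\qquad\widetilde G(\tau)=G_\infty(t\tau)+t^{-\gamma}h(\tau).
\]
Extend $G_*$ and $\widetilde G$ symmetrically to $[0,1]$. The function $h$ is $\tau^{2-\gamma}$ times a smooth function, so $\widetilde G$ is Lipschitz and $\widetilde G(0)=1$. Below, $x_m,y_k,a_k,d_k$ are the coefficients of $\widetilde G$. We show that both sums in \eqref{bog} tend to zero.

\emph{Large $k$.} For $m>0$ and $k\geq1$,
\begin{align*}
x_m-x\Big(\frac{m\pi}t\Big)&=t^{-\gamma}\int_0^{1/2}h'\cos(m\pi\tau)\,d\tau-\int_{t/2}^\infty G_\infty'\cos\frac{m\pi\tau}t\,d\tau,\\
ty_k-y\Big(\frac{2k\pi}t\Big)&=4qt\int_0^{1/2}\big(\widetilde G(\tau)^{q-1}-G_\infty(t\tau)^{q-1}\big)\cos(2k\pi\tau)\,d\tau\\
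&\quad-4q\int_{t/2}^\infty G_\infty^{q-1}\cos\frac{2k\pi\tau}t\,d\tau .
\end{align*}
The function $h'$ has bounded variation. The difference $\widetilde G(\tau)^{q-1}-G_\infty(t\tau)^{q-1}$ vanishes at $0$ and has derivative $O(t^{\gamma-1})$ on $[0,1/2]$, by the bounds on $G_\infty$ and $G_\infty'$. The functions $G_\infty'$ and $G_\infty^{q-1}$ are monotone. One integration by parts therefore shows that the two right sides are $O(t^{-\gamma}/m)$ and $O(t^\gamma/k)$, respectively.

Let $\nu=2k\pi/t$. By \eqref{xrep}, $x(\omega)$ increases and $x(\omega)/\omega^2$ decreases. With \eqref{xy} and \eqref{zeroeq}, this gives, uniformly in $t\geq1$,
\[
a_{\pm k}=x(\nu)\big(1+O(1/k)\big),\qquad x(\nu)(1+ty_k)=1+O(k^{\gamma-1}).
\]
So for $|k|$ larger than a constant, the numbers $a_k$ and $1+ty_k$ are positive, and the $k$-th terms in \eqref{bog} are $O(|k|^{2\gamma-2})$. This bound is summable because $\gamma\leq1/3$.

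\emph{Fixed $k\geq0$.} By Lemma \ref{conformal}, $t^\gamma\widetilde G\to G_*$ on $(0,1)$, and $t^\gamma\widetilde G\leq C\tau^{-\gamma}$ on $(0,1/2]$. By dominated convergence, $t^\gamma a_{\pm k}$ and $t^{1-\gamma}y_k$ converge to the corresponding coefficients $a_{\pm k}^*$ and $y_k^*$ of $G_*$. We use the classical integral
\[
\int_0^1(\sin\pi\tau)^{\theta-1}e^{i\mu\pi\tau}\,d\tau=\frac{2^{1-\theta}\,\Gamma(\theta)\,e^{i\mu\pi/2}}{\Gamma(\frac{\theta+1+\mu}2)\,\Gamma(\frac{\theta+1-\mu}2)}\qquad(\theta>0)
\]
with $\theta=1-\gamma$ and $\theta=\gamma$. Together with the reflection formula, it gives
\begin{align*}
a_k^*=a_{-k}^*&=b\,(2\pi)^\gamma\,\Gamma(1-\gamma)\cos\frac{\pi\gamma}2\cdot\frac{\Gamma(k+\frac{1+\gamma}2)}{\Gamma(k+\frac{1-\gamma}2)},\\
y_k^*&=4qb^{q-1}(2\pi)^{-\gamma}\,\Gamma(\gamma)\cos\frac{\pi\gamma}2\cdot\frac{\Gamma(k+\frac{1-\gamma}2)}{\Gamma(k+\frac{1+\gamma}2)} .
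\end{align*}
These numbers are positive, and $a_k^*y_k^*=1$ by \eqref{b}. Hence $a_k/a_{-k}\to1$ and $d_k(1+ty_k)\to1$.

It follows that $\widetilde G\in\cA_t$ for large $t$, and dominated convergence in \eqref{bog} gives $F_t(\widetilde G)\to S_q$. Since $p(t)\leq F_t(\widetilde G)$, the proof is complete. \qed

\section{The spectrum}\label{spec}
\subsection{Proof of Theorem \ref{main3}}
For $t<0$,
\[
|t|n\|Q\|^2\leq\log\Tr e^{-tnQ^2}\leq|t|n\|Q\|^2+\frac n2\log2 .
\]
By Theorem \ref{main1}, $\|Q\|^2$ converges almost surely to a finite constant $\kappa_q^2$, and
\begin{equation}\label{edge}
0\leq p(t)-|t|\kappa_q^2\leq\tfrac12\log2\qquad(t<0).
\end{equation}
The spectrum is symmetric, so this gives both edges.

To see that $\kappa_q^2\geq2$, consider $G_t$ for $t\leq-1$, and let $\xi^2=\sum_{m\text{ odd}}(1-x_m)^2$. Since $\varphi(u)\geq u^2/2$ for $-1<u\leq0$, we have
\[
p(t)\geq|t|+\frac{\xi^2}4+\frac14\sum_kt^2y_k^2 .
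\]
In particular $\xi^2\leq C|t|$. By Lemma \ref{bps}, $\sum_k(1-d_k)y_k=2$, and by definition $\|1-d\|_{\ell^2}\leq\xi+C$. Summing $t^2y_k^2\geq2|t|(1-d_k)y_k-(1-d_k)^2$ over $k$, we get $p(t)\geq2|t|-C|t|^{1/2}$. Hence $\kappa_q^2\geq2$.

Let $\sigma(E)=\inf_t(p(t)+tE)$, so that $s(\lambda)=\sigma(\lambda^2)$. This function is concave and upper semicontinuous. By Theorem \ref{main2} and \eqref{edge}, it is nonnegative on $[0,\kappa_q^2]$ and equals $-\infty$ elsewhere. So it is continuous on $[0,\kappa_q^2]$. We have $\sigma(0)=\inf p=S_q>0$, and concavity gives $\sigma>0$ on $[0,\kappa_q^2)$. Since $p'(0)=q-1-D_0(0)=-1$, we also have $\sigma(1)=p(0)=\frac12\log2$.

The function $p$ is finite and differentiable on $\R$. By the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}, almost surely the measures $L_n^{-1}\sum_j\delta_{\lambda_j^2}$ satisfy the large deviation principle with speed $n$ and rate function $\frac12\log2-\sigma$. By the symmetry of the spectrum, $\#\{j:\lambda_j\in I\}$ is within a factor $2$ of the number of $j$ with $\lambda_j^2\in\{\lambda^2:\lambda\in I\}$. The latter set is a relatively open interval in $[0,\infty)$ that meets $[0,\kappa_q^2)$. By the continuity of $\sigma$, the upper and lower large deviation bounds agree on it. \qed

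\subsection{Proof of Theorem \ref{main4}}
We use the theorem of Adams, Lax and Phillips \cite{ALP}. It states that if $L=2^r(2l+1)$, then the largest number of complex $L\times L$ matrices whose nontrivial real linear combinations are all nonsingular is $2r+2$. For $L=L_n$ this number is $n+2$.

Let $f(J)=\min_j|\lambda_j|$. By Lemma \ref{norms}, $f$ is $\ell$-Lipschitz with $\ell=Cn^{-(q+1)/4}$. Take independent copies $J^1,\dots,J^{n+3}$ of $J$. For $\theta\in\R^{n+3}$ put $J(\theta)=\sum_r\theta_rJ^r$, and for unit vectors $\theta$ put $X_\theta=f(J(\theta))$. Each $X_\theta$ has the law of $f(J)$. By the theorem just quoted, $\min_\theta X_\theta=0$ for every realization.

The increments of $X$ are controlled by an argument of Schechtman \cite{Sc}. For unit vectors $\theta,\theta'$, the vectors $u=(\theta+\theta')/2$ and $v=(\theta-\theta')/2$ are orthogonal, so $J(u)$ and $J(v)$ are independent. Given $J(u)$, the difference
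\[
X_\theta-X_{\theta'}=f(J(u)+J(v))-f(J(u)-J(v))
\]
is an odd $2\ell$-Lipschitz function of $J(v)$. It is therefore centered and subgaussian with parameter $\ell|\theta-\theta'|$. For a fixed unit vector $\theta_0$, Dudley's entropy bound on the sphere gives
\[
\e f(J)=\e\max_\theta(X_{\theta_0}-X_\theta)\leq C\ell\sqrt n .
\]
By Gaussian concentration, $f(J)\leq C\ell\sqrt n$ with probability at least $1-e^{-n}$. On this event $nf(J)^2\leq Cn^{2-(q+1)/2}=Cn^{(3-q)/2}$. \qed

\end{document}
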